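\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcT}{\mathcal{T}}
\newcommand{\Rat}{\mathrm{Rat}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\hcrit}{h_{\mathrm{crit}}}

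\begin{document}
\title{Rigidity of rational maps of degree $n$ with $2n-2$ prescribed multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, outside the flexible Latt\`es family, a rational map of degree $n\ge 2$ is determined up to finitely many conjugacy classes by the multipliers of any $2n-2$ of its periodic orbits, provided that their periods exceed a constant depending only on $n$. The number $2n-2$ cannot be lowered. For polynomials, any $n-1$ such orbits suffice.
\end{abstract}

\section{Introduction}
The moduli space of rational maps of degree $n\ge2$ has dimension $2n-2$, so one may hope to recover a map from the multipliers of $2n-2$ of its periodic orbits. We show that this is possible, up to finite ambiguity, for \emph{every} map and \emph{every} choice of orbits, with two provisos: the map is not a flexible Latt\`es map, and the periods are larger than a constant that depends only on $n$.

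Earlier results are of two kinds. Those of the first kind use few multipliers and apply to generic maps. Extending a theorem of Zarhin~\cite{Zarhin}, Gorbovickis~\cite{G_poly} proved that the multipliers of any $n-1$ periodic orbits are algebraically independent on the space of polynomials of degree $n$. He later proved the same for any $2n-2$ periodic orbits of rational maps, provided that at most $n$ of them are fixed points~\cite{G_rat,G_deg}. Algebraic independence means that a general fiber of the multiplier map is finite. It says nothing about a particular fiber, and infinite fibers do occur (Remark~\ref{sharp_rem}). The transversality theory of Epstein~\cite{Epstein} and Levin~\cite{Levin} does apply to individual maps, but its conclusions about multipliers concern non-repelling orbits.

Results of the second kind apply to all maps and use many multipliers. By McMullen's theorem~\cite{McMullen}, a map outside the flexible Latt\`es family is determined up to finitely many choices by the multipliers of all its periodic orbits. Gauthier, Okuyama and Vigny~\cite{GOV} showed that it is enough to take all orbits of one sufficiently large period $m$, of which there are about $n^m/m$. For generic maps the finite ambiguity can be removed~\cite{JiXie}, even if one uses only the orbits of periods $1$ and $2$~\cite{Huguin,Zhang}. Our theorem uses as few multipliers as the results of the first kind, and it holds wherever McMullen's theorem does.

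The proof is a count of critical points. Suppose that $2n-2$ long orbits have constant multipliers along an algebraic curve. We find a point at infinity of the curve where each of these orbits captures its own critical point in a cycle of very small disks. Near that point the family is almost postcritically finite. We then apply Thurston's iteration to the whole family at once, and conclude that the family does not degenerate there after all.

\subsection{The space of maps with $k$ distinguished periodic orbits}
Let $\Rat_n\subset\bbP^{2n+1}$ be the space of rational maps of degree $n\ge2$, and let $\mcM_n$ be its quotient by M\"obius conjugacy. By $\mcL_n\subset\mcM_n$ we denote the locus of flexible Latt\`es maps. It is a closed algebraic curve defined over $\mathbb Q$ if $n$ is a square, and it is empty otherwise. The period of an orbit always means its exact period.

\begin{definition}
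For $\bfm=(m_1,\dots,m_k)$, let $N^n_\bfm\subset\Rat_n\times(\bbP^1)^k$ be the set of all $(f,z_1,\dots,z_k)$ such that $z_1,\dots,z_k$ lie on distinct periodic orbits of $f$, of periods $m_1,\dots,m_k$ respectively. Let $\pi\colon N^n_\bfm\to\mcM_n$ be the natural projection.
\end{definition}

The set $N^n_\bfm$ is a quasiprojective algebraic set. The distinguished orbits are allowed to be parabolic.

\subsection{The multiplier map}
The multiplier map $\Lambda\colon N^n_\bfm\to\bbC^k$ is given by
$$
\Lambda(f,z_1,\dots,z_k)=\big((f^{m_1})'(z_1),\dots,(f^{m_k})'(z_k)\big),
$$
where $f^m$ is the $m$-th iterate of $f$. Our main result is the following.

\begin{theorem}\label{main_th}
For every $n\ge2$ there is an integer $m_0=m_0(n)$ with the following property. If $k=2n-2$ and $m_1,\dots,m_k\ge m_0$, then for every $\lambda\in\bbC^{k}$ the set
$$
\pi\big(\Lambda^{-1}(\lambda)\big)\setminus\mcL_n
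$$
is finite.
\end{theorem}

The same $m_0$ serves in all statements below.

\begin{theorem}\label{poly_th}
Let $m_1,\dots,m_{n-1}\ge m_0$ and $\lambda_1,\dots,\lambda_{n-1}\in\bbC$. Only finitely many monic centered polynomials of degree $n$ have $n-1$ distinct periodic orbits with these periods and these multipliers.
\end{theorem}

Theorem~\ref{main_th} implies that multipliers are independent near every individual map, and it gives an independence statement on every subvariety of $\mcM_n$.

\begin{corollary}\label{main_cor}
Let $k\le 2n-2$.

(a) Suppose that $f\in\Rat_n$ is not a flexible Latt\`es map. Take any $k$ distinct periodic orbits of $f$ with periods at least $m_0$ and multipliers different from $1$. Then their multipliers define an open map from a neighborhood of $f$ to $\bbC^k$.

(b) Let $V\subset\mcM_n$ be an irreducible subvariety not contained in $\mcL_n$. The multipliers of any $k$ distinct periodic orbits with periods at least $m_0$, regarded as algebraic functions on $V$, generate a field of transcendence degree at least $k-\operatorname{codim}V$ over $\bbC$.
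\end{corollary}

It also gives bounds that involve no condition on the periods.

\begin{corollary}\label{unif_cor}
There is an integer $N=N(n)$ with the following properties.

(a) Outside $\mcL_n$, the periods and multipliers of any $N$ distinct periodic orbits determine a point of $\mcM_n$ up to finitely many choices.

(b) If $f\in\Rat_n$ has $N$ distinct periodic orbits whose multipliers are algebraic numbers, then $f$ is a flexible Latt\`es map or is conjugate to a map with algebraic coefficients.
\end{corollary}

\begin{remark}\label{sharp_rem}
Since $\dim\mcM_n=2n-2$, fewer multipliers cannot suffice in Theorem~\ref{main_th}. Some lower bound on the periods is needed as well. For $n\ge3$ this follows from the holomorphic index formula, which relates the multipliers of the $n+1\le 2n-2$ fixed points. For $n=2$, Milnor~\cite{Milnor} found that the line $\mathrm{Per}_2(-3)$ is a component of $\mathrm{Per}_3(1)$. So the multipliers of periods $2$ and $3$ are both constant along a curve, although they are algebraically independent. We do not compute $m_0$. Our value depends on the constant in Ingram's height inequality (Theorem~\ref{Ingram_th}), whose proof uses McMullen's theorem.
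\end{remark}

\subsection{Constant multipliers in families}
Let $B$ be a smooth complex projective curve, and let $K=\bbC(B)$. A \emph{family} is a rational map $f$ of degree $n$ with coefficients in $K$. Its specialization $f_t$ belongs to $\Rat_n$ for all but finitely many $t\in B$. We call the family \emph{essential} if its image in $\mcM_n$ is neither a point nor contained in $\mcL_n$. Critical and periodic points of $f$ are taken in $\bbP^1(\overline K)$. A multiplier is \emph{constant} if it lies in $\bbC$. We call a periodic orbit \emph{free} if no critical point lies on it or is mapped to it by an iterate of $f$.

Both theorems above follow from an analogue of the Fatou--Shishikura inequality, in which ``non-repelling'' is replaced by ``constant''.

\begin{theorem}\label{fam_th}
Let $f$ be an essential family of degree $n$. Let $q$ be the number of its critical points with infinite orbit, counted without multiplicity. Then fewer than $q$ free periodic orbits of period at least $m_0$ have constant multiplier.
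\end{theorem}

\section{The strategy of the proof}
We first deduce the other statements from Theorem~\ref{fam_th}.

\begin{proof}[Proof of Theorems~\ref{main_th} and~\ref{poly_th}]
Suppose that the set in Theorem~\ref{main_th} is infinite. Then $\Lambda^{-1}(\lambda)$ contains an irreducible curve whose image in $\mcM_n$ is neither a point nor contained in $\mcL_n$. This curve gives an essential family with $2n-2$ distinct periodic orbits of constant multiplier. If exactly $a$ of them are not free, then at least $a$ critical points are preperiodic, so $q\le 2n-2-a$. The remaining $2n-2-a$ orbits contradict Theorem~\ref{fam_th}.

A conjugacy class contains only finitely many monic centered polynomials, and no polynomial is a Latt\`es map. So a counterexample to Theorem~\ref{poly_th} also gives an essential family. Now $\infty$ is a fixed critical point, so $q\le n-1-a$, and we conclude in the same way.
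\end{proof}

\begin{proof}[Proof of Corollaries~\ref{main_cor} and~\ref{unif_cor}]
In Corollary~\ref{main_cor} we may assume that $k=2n-2$. Indeed, we can add further orbits of large period with multipliers different from $1$. Forgetting a multiplier preserves openness, and it lowers the transcendence degree by at most one.

In (a), every fiber of the local multiplier map lies in finitely many conjugacy classes. Hence it has dimension $3=\dim\Rat_n-k$, and a holomorphic map to $\bbC^k$ with fibers of this dimension is open. In (b), the orbits define an irreducible subvariety of $N^n_\bfm$ that is dominant and generically finite over $V$. By Theorem~\ref{main_th}, the map $\Lambda$ is generically finite on it, so the transcendence degree is $\dim V$.

For Corollary~\ref{unif_cor}, put $N=2n-2+\sum_{m<m_0}(n^m+1)$. Among any $N$ periodic orbits, at least $2n-2$ have period at least $m_0$. This proves (a). If $\lambda\in\Qbar^{\,2n-2}$, then the finite set in Theorem~\ref{main_th} is invariant under $\mathrm{Aut}(\bbC/\Qbar)$, so it consists of algebraic points. This proves (b).
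\end{proof}

The proof of Theorem~\ref{fam_th} rests on two lemmas. For $v\in B$, put $|a|_v=e^{-\ord_v a}$ for $a\in K$, and let $\bbC_v$ be the completion of an algebraic closure of the completion of $K$ at $v$. We write $\|\cdot\|_v$ for the maximum norm of a vector, or of the coefficients of a polynomial map. For $x,y\in\bbP^1(\bbC_v)$, represented by vectors in $\bbC_v^2$, put
$$
D_v(x,y)=-\log\frac{|x\wedge y|_v}{\|x\|_v\,\|y\|_v}\in[0,\infty].
$$
Then $D_v(x,z)\ge\min\{D_v(x,y),D_v(y,z)\}$. A \emph{disk of depth} $s>0$ is a set of the form $\{y: D_v(x,y)\ge s\}$. Every point of a disk is its center, and two disks are either disjoint or nested. We say that $f$ has \emph{good reduction} at $v$ if $f_t$ converges in $\Rat_n$ as $t\to v$.

\begin{lemma}\label{capture_l}
There is $m_0=m_0(n)\ge4$ with the following property. Let $f$ be an essential family, and let $\mcO_1,\dots,\mcO_p$ be distinct periodic orbits of $f$, where $p\le 2n-2$. Assume that the first $q$ of them have periods at least $m_0$ and constant nonzero multipliers. Then, after a finite extension of $K$ and a conjugation, these orbits and all critical points are defined over $K$, and there are a point $v\in B$ and disks $U_x\ni x$ in $\bbP^1(\bbC_v)$, indexed by $x\in\mcO_1\cup\dots\cup\mcO_q$, such that

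(i) no conjugate of $f$ over $K$ has good reduction at $v$;

(ii) $f(U_x)\subset U_{f(x)}$;

(iii) $U_x$ contains no point of $\mcO_1\cup\dots\cup\mcO_p$ other than $x$;

(iv) for each $i\le q$, one of the disks $U_x$ with $x\in\mcO_i$ contains a critical point.
\end{lemma}

\begin{lemma}\label{thurston_l}
Let $f$ be a family whose critical points are defined over $K$, and let $v\in B$. Let $c_1,\dots,c_q$ be critical points, where $q\ge1$, and let $m_1,\dots,m_q\ge4$. Assume that all other critical points are preperiodic, and let $Q$ be the union of the forward orbits of their images. Assume that the points $f^j(c_i)$, for $1\le i\le q$ and $0\le j<m_i$, are pairwise distinct and lie outside $Q$. Let $P$ be the union of $Q$ and these points. If
\begin{equation}\label{close_eq}
D_v\big(c_i,f^{m_i}(c_i)\big)>D_v(c_i,y)\qquad\text{for all $i$ and all $y\in P\setminus\{c_i\}$},
\end{equation}
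then some conjugate of $f$ over $K$ has good reduction at $v$.
\end{lemma}

Lemma~\ref{capture_l} is proved in Sections~\ref{local_sec}--\ref{capture_sec}, and Lemma~\ref{thurston_l} in Section~\ref{thurston_sec}.

\begin{proof}[Proof of Theorem~\ref{fam_th}]
By Proposition~\ref{height_p} below, an essential family has positive critical height, so $q\ge1$. Suppose that $\mcO_1,\dots,\mcO_q$ are distinct free orbits with periods $m_i\ge m_0$ and constant multipliers. These multipliers are nonzero because the orbits are free. Let $\mcO_{q+1},\dots,\mcO_p$ be the periodic orbits on which the preperiodic critical points land. Then $p\le2n-2$ and all $p$ orbits are distinct, so Lemma~\ref{capture_l} applies.

By (iii), the disks $U_x$ are pairwise disjoint. By (ii), an orbit that enters one of them stays in their union forever. Hence, by (iii), the orbits of the preperiodic critical points avoid all the disks. It now follows from (iv) that the $q$ critical points with infinite orbit can be numbered $c_1,\dots,c_q$ so that $c_i$ lies in a disk around a point of $\mcO_i$.

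The points $f^j(c_i)$ with $0\le j<m_i$ lie in pairwise different disks. The disk that contains $c_i$ also contains $f^{m_i}(c_i)$, and it contains no point of $P\setminus\{c_i\}$. So~(\ref{close_eq}) holds, and Lemma~\ref{thurston_l} contradicts (i).
\end{proof}

\section{Local estimates}\label{local_sec}
In this section we fix $v\in B$ and drop it from the notation. We assume that the critical points of $f$ are defined over $K$. Sums and products over critical points $c$ are taken with multiplicity.

Let $F$ be a homogeneous lift of $f$, and put $G_F(x)=\lim n^{-\ell}\log\|F^\ell(x)\|$ for $x\in\bbC_v^2\setminus\{0\}$. Choose lifts of the critical points, and write the Jacobian determinant of $F$ as $J_F(X)=\alpha\prod_c(X\wedge c)$. Define
\begin{align*}
r&=2n\log\|F\|-\log|\Res F|,\\
g(x,y)&=-\log|x\wedge y|+G_F(x)+G_F(y)-\frac{\log|\Res F|}{n(n-1)},\\
L&=\log|\alpha|+\sum_cG_F(c)-\frac2n\log|\Res F|.
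\end{align*}
None of these depends on the choice of lifts. We have $r\ge0$, with equality exactly when $f$ has good reduction. The function $g$ is the Arakelov--Green function of $f$~\cite{BR}. The expression for $L$ is DeMarco's formula for the Lyapunov exponent~\cite{DeMarco}, which we take as a definition. It is unchanged when $F$ is conjugated by an element of $\mathrm{SL}_2(\bbC_v)$, so $L$ is invariant under all M\"obius conjugations.

For the rest of the section we scale $F$ and all lifts of points to have norm $1$. Then $|\Res F|=e^{-r}$, and the function $u(x)=\log\|F(x)\|$ takes values in $[-r,0]$. Put
$$
G_\ell(x)=n^{-\ell}\log\|F^\ell(x)\|=\sum_{j=0}^{\ell-1}n^{-j-1}u(f^j(x)),\qquad G=\lim_{\ell\to\infty} G_\ell .
$$
Then $G$ and $G_\ell$ take values in $[-r,0]$, we have $|G-G_\ell|\le rn^{-\ell}$, and $u=nG-G\circ f$. Also,
$$
g(x,y)=D(x,y)+G(x)+G(y)+\frac{r}{n(n-1)}.
$$
Since $|\alpha|=\|J_F\|\le1$, we obtain
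\begin{equation}\label{Lr_eq}
L\le r.
\end{equation}
The polynomial $F(X)\wedge F(Y)$ is the product of $X\wedge Y$ and a polynomial of norm at most $1$. Therefore
\begin{equation}\label{lip_eq}
D(f(x),f(y))\ge D(x,y)-2r.
\end{equation}

Let $f^\#(x)=|J_F(x)|/\|F(x)\|^2$ be the derivative of $f$ in the chordal metric $e^{-D}$. Its product along a periodic orbit is the absolute value of the multiplier. We have $\log f^\#(x)=\log|\alpha|-\sum_cD(x,c)-2u(x)$. Substituting $u=nG-G\circ f$, we get
\begin{equation}\label{der_eq}
\log f^\#(x)=L-\sum_cg(x,c)+2G(f(x))-2G(x)
\end{equation}
for every non-critical point $x$.

\begin{lemma}\label{disk_l}
Suppose that $s>2r$ and that $s\ge D(x,c)$ for all critical points $c$. If $D(x,y)\ge s$, then $D(f(x),f(y))\ge s-\log f^\#(x)$.
\end{lemma}
\begin{proof}
After isometric changes of coordinates in the source and in the target, we may assume that $x=f(x)=0$. By~(\ref{lip_eq}), $|f|<1$ on the disk $|z|\le e^{-s}$. So $f(z)=\sum_{i\ge1}b_iz^i$ on this disk, with $|b_1|=f^\#(x)$. The derivative has no zeros in $|z|<e^{-s}$, and hence $|ib_i|e^{-(i-1)s}\le|b_1|$ for all $i$. As $|i|=1$, this gives $|f(z)|\le|b_1|e^{-s}$.
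\end{proof}

For $\ell\ge1$, define the truncated Green function
$$
g_\ell(x,y)=\min\{D(x,y),2\ell r\}+G_\ell(x)+G_\ell(y)+\frac{(1-n^{-\ell})\,r}{n(n-1)}.
$$
With the notation $a^+=\max\{a,0\}$, it satisfies
\begin{equation}\label{trunc_eq}
g_\ell(x,x)\le3\ell r,\qquad
\big|g(x,y)-g_\ell(x,y)-(D(x,y)-2\ell r)^+\big|\le3rn^{-\ell}\quad(x\ne y).
\end{equation}
The next lemma is a form of the positivity of energy that underlies the estimates of Baker~\cite{Baker} and of Favre and Rivera-Letelier~\cite{FRL}. We include a direct proof.

\begin{lemma}\label{psd_l}
For every finite set $Z\subset\bbP^1(\bbC_v)$, the matrix $(g_\ell(x,y))_{x,y\in Z}$ is positive semidefinite.
\end{lemma}
\begin{proof}
Put $M=2\ell r$. For each $s\ge0$, the condition $D(x,y)>s$ is an equivalence relation, so its indicator function is a positive semidefinite kernel. Integrating over $s\in[0,M]$, we see that $\min\{D,M\}$ defines a positive semidefinite form $\langle\cdot,\cdot\rangle$ on finitely supported real measures.

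Let $H=F^\ell$ and $d=n^\ell$. The formula for the resultant of a composition gives
$$
\rho:=-d^{-2}\log|\Res H|=\frac{(1-n^{-\ell})\,r}{n(n-1)}.
$$
The residue field is infinite. So for any $N$ we can choose points $a_1,\dots,a_N$ with $D(a_i,a_j)=0$ for $i\ne j$ and $D(a_i,f^\ell(x))=0$ for $x\in Z$. Write
$$
H(X)\wedge a_i=\alpha_i\prod_{k=1}^d(X\wedge z_{ik}),\qquad \|z_{ik}\|=1,
$$
and put $\nu_i=d^{-1}\sum_k\delta_{z_{ik}}$ and $A_i=d^{-1}\log|\alpha_i|$. By~(\ref{lip_eq}), we have $D(x,z_{ik})\le M$ for $x\in Z$, and $D(z_{ik},z_{jk'})\le M$ for $i\ne j$. So the truncation has no effect on these pairs. Since $|H(x)\wedge a_i|=\|H(x)\|$ and $|\Res(H\wedge a_i,H\wedge a_j)|=|\Res H|$, we get
$$
\langle\delta_x,\nu_i\rangle=A_i-G_\ell(x),\qquad
\langle\nu_i,\nu_j\rangle=A_i+A_j+\rho\quad(i\ne j).
$$
The first identity shows that $-r\le A_i\le M$. Also, $0\le\langle\nu_i,\nu_i\rangle\le M$. Hence $\nu=N^{-1}\sum_i\nu_i$ satisfies
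$$
\langle\delta_x-\nu,\delta_y-\nu\rangle=g_\ell(x,y)+O(1/N)\qquad(x,y\in Z).
$$
The left-hand side is a positive semidefinite matrix. Now let $N\to\infty$.
\end{proof}

\section{The choice of a point of degeneration}\label{global_sec}
From now on, $C$ denotes positive constants that depend only on $n$ and may change from line to line.

For a point of a projective space over $K$, let $h$ denote its height, that is, the degree of the corresponding map from $B$. In particular, $h(f)=\sum_v\log\|F\|_v$. Let $\hat h_f(x)=\lim n^{-\ell}h(f^\ell(x))$ be the canonical height, and let $\hcrit(f)=\sum_c\hat h_f(c)$ be the critical height. Preperiodic points have canonical height zero. The product formula gives
\begin{equation}\label{prod_eq}
R:=\sum_vr_v=2n\,h(f),\qquad \sum_vL_v=\hcrit(f),\qquad \sum_vg_v(x,y)=\hat h_f(x)+\hat h_f(y)
\end{equation}
for distinct $x,y\in\bbP^1(K)$.

We use the same notation for the absolute Weil height, the canonical height and the critical height over $\Qbar$. The only global input from dynamics is the following theorem of Ingram~\cite[Theorem~1]{Ingram}; see also~\cite{GOV}.

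\begin{theorem}\label{Ingram_th}
Let $h_{\mcM}$ be an ample Weil height on $\mcM_n$. There are constants $b_1,b_2>0$ such that $\hcrit\ge b_1h_{\mcM}-b_2$ on $(\mcM_n\setminus\mcL_n)(\Qbar)$.
\end{theorem}

We need its counterpart for families.

\begin{proposition}\label{height_p}
There is $\kappa=\kappa(n)>0$ such that every essential family, after a finite extension of $K$ and a conjugation, satisfies $\hcrit(f)\ge\kappa R>0$.
\end{proposition}
\begin{proof}
We first construct a constructible set $S\subset\Rat_n$, defined over $\Qbar$, that maps onto $\mcM_n$ and satisfies $h\le Ch_{\mcM}+C$ on $S(\Qbar)$. Let $Y\subset\mcM_n$ be an irreducible closed subvariety defined over $\Qbar$. Lift its generic point to a map with coefficients in a finite extension of $\Qbar(Y)$, one of the coefficients being $1$. The other coefficients satisfy monic equations whose coefficients are regular on a dense open set $Y'\subset Y$. After shrinking $Y'$, we obtain a subvariety of $\Rat_n$ that is finite and surjective over $Y'$, and the monic equations give the height bound on it. Starting with $Y=\mcM_n$, we repeat this for the components of $Y\setminus Y'$. The process ends by Noetherian induction.

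By Theorem~\ref{Ingram_th}, there is $b=b(n)>0$ such that $\hcrit(f_0)\ge3b\,h(f_0)-C$ for all $f_0\in S(\Qbar)$ that are not flexible Latt\`es maps. Recall the standard estimate $|\hat h_{f_0}-h|\le C(h(f_0)+1)$ on $\bbP^1(\Qbar)$; see~\cite{CS}. Over $K$ we likewise have $|\hat h_f-h|\le Ch(f)$, because $-r_v\le G_v\le0$. So we can fix $\ell=\ell(n)$ such that $\hcrit$ differs from $n^{-\ell}\sum_ch(f^\ell(c))$ by at most $b\,h(f)+C$ over $\Qbar$, and by at most $b\,h(f)$ over $K$. In particular, for $f_0$ as above,
\begin{equation}\label{weil_eq}
n^{-\ell}\sum_ch(f_0^\ell(c))\ge2b\,h(f_0)-C.
\end{equation}

Now let $f$ be an essential family. After a finite extension and a conjugation, its critical points are defined over $K$, and $f_t\in S$ for all but finitely many $t$. We claim that
\begin{equation}\label{deg_eq}
n^{-\ell}\sum_ch(f^\ell(c))\ge2b\,h(f).
\end{equation}
Suppose first that $B$, $f$ and the critical points are defined over $\Qbar$. Let $h_B$ be a height on $B$ associated with a divisor of degree one. For any morphism $\xi$ from $B$ to a projective space, the ratio $h(\xi(t))/h_B(t)$ tends to the degree of $\xi$ as $h_B(t)\to\infty$. So~(\ref{deg_eq}) follows by applying~(\ref{weil_eq}) to $f_t$ and dividing by $h_B(t)$.

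In general, these data are defined over a finitely generated $\Qbar$-subalgebra of $\bbC$. Specialization at a general $\Qbar$-point of its spectrum gives an essential family over $\Qbar$ that again lies in $S$. It also preserves the finitely many degrees in~(\ref{deg_eq}). This proves the claim.

Thus $\hcrit(f)\ge b\,h(f)$. Since $h(f)>0$, we can take $\kappa=b/(2n)$.
\end{proof}

The inequality in Proposition~\ref{height_p} persists under further finite extensions of $K$. For a finite set $Z\subset\bbP^1(K)$, put
$$
E_v(Z,\ell)=\sum_{x,y\in Z}g_{\ell,v}(x,y),\qquad
T_v(Z,\ell)=\sum_{\substack{x,y\in Z\\ x\ne y}}\big(D_v(x,y)-2\ell r_v\big)^+ .
$$
Both quantities are nonnegative, the first by Lemma~\ref{psd_l}. If $Z$ consists of periodic points, then~(\ref{trunc_eq}) and~(\ref{prod_eq}) give
\begin{equation}\label{energy_eq}
\sum_v\big(E_v(Z,\ell)+T_v(Z,\ell)\big)\le3\big(|Z|^2n^{-\ell}+\ell|Z|\big)R.
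\end{equation}

Let $f$ and $\mcO_1,\dots,\mcO_p$ be as in Lemma~\ref{capture_l}, and let $m_i$ be the period of $\mcO_i$. We may assume that the conclusion of Proposition~\ref{height_p} holds, and that these orbits and the critical points are defined over $K$. For $i\le q$, put $\ell_i=\lceil\log_nm_i\rceil$. Cut $\mcO_i$ into at most $\sqrt{m_i}+1$ \emph{blocks}, each consisting of at most $\sqrt{m_i}+1$ consecutive points of the orbit.

The next lemma finds one point of $B$ where the Lyapunov exponent is large and all the orbits are well distributed. A similar use of the product formula appears in Looper's work on polynomials~\cite{Looper}.

\begin{lemma}\label{place_l}
There are a constant $A=A(n)$ and a point $v\in B$ such that $r_v>0$, $L_v\ge\kappa r_v/2$, and for every $i\le q$,
\begin{align}
\sum_{\text{blocks }\beta\subset\mcO_i}E_v(\beta,\ell_i)&\le A\ell_im_i\,r_v,\label{E_eq}\\
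T_v(\mcO_i\cup\mcO_j,\ell_i)&\le A\ell_i\frac{m_j^2}{m_i}\,r_v\quad\text{for all $j\le p$ with $m_j\ge m_i$}.\label{T_eq}
\end{align}
The case $j=i$ is included in~(\ref{T_eq}).
\end{lemma}
\begin{proof}
Let $W$ be the set of all $v$ with $r_v>0$ and $L_v\ge\kappa r_v/2$. By~(\ref{Lr_eq}),~(\ref{prod_eq}) and Proposition~\ref{height_p},
$$
\kappa R\le\sum_vL_v\le\sum_{v\in W}r_v+\frac{\kappa R}2 ,
$$
so $\sum_{v\in W}r_v\ge\kappa R/2$. Put
$$
\Phi_v=\sum_{i\le q}\Big(\frac1{\ell_im_i}\sum_{\beta\subset\mcO_i}E_v(\beta,\ell_i)+\sum_{j\,:\,m_j\ge m_i}\frac{m_i}{\ell_im_j^2}\,T_v(\mcO_i\cup\mcO_j,\ell_i)\Big)\ge0.
$$
Since $n^{\ell_i}\ge m_i$, inequality~(\ref{energy_eq}) gives $\sum_v\Phi_v\le(6q+18qp)R\le CR$. Hence some $v\in W$ satisfies $\Phi_v\le(2C/\kappa)\,r_v$.
\end{proof}

\section{Capture of critical points}\label{capture_sec}
In this section we prove Lemma~\ref{capture_l}. That non-archimedean attracting orbits and rescaling limits use up critical points is known from the work of Benedetto, Ingram, Jones and Levy~\cite{BIJL} and of Kiwi~\cite{Kiwi}. Our orbits are indifferent at $v$. What forces them to capture critical points is that they are well distributed while $L_v>0$.

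Fix the point $v$ from Lemma~\ref{place_l} and drop it from the notation. Let $\mcO=\mcO_i$ with $i\le q$, and write $m=m_i$ and $\ell=\ell_i$. The orbit $\mcO$ contains no critical point, since its multiplier is nonzero. By~(\ref{T_eq}) with $j=i$, we have $T(\mcO,\ell)\le A\ell mr$.

\begin{lemma}\label{sep_l}
Distinct points $x,y\in\mcO$ satisfy $D(x,y)\le C\sqrt{\ell m}\,r$.
\end{lemma}
\begin{proof}
Put $w=D(x,y)-2\ell r$. As $\ell\le m$, we may assume that $w>0$. The ordered pairs $(f^j(x),f^j(y))$ with $0\le j<m$ are distinct. By~(\ref{lip_eq}), each of them with $j\le w/(4r)$ contributes at least $w/2$ to $T(\mcO,\ell)$. Therefore
$$
\frac w2\,\min\Big\{m,\frac w{4r}\Big\}\le A\ell mr,
$$
which gives $w\le\max\{2A\ell,\sqrt{8A\ell m}\}\,r$.
\end{proof}

For each critical point $c$, choose a point $x_c\in\mcO$ that maximizes $D(x_c,c)$. We show that only this closest approach to $c$ matters.

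\begin{lemma}\label{sum_l}
For every set $I\subset\mcO$ of consecutive points of the orbit,
$$
\sum_{x\in I}\log f^\#(x)\ \ge\ |I|\,L-\sum_{c\,:\,x_c\in I}D(x_c,c)-\Delta,\qquad\text{where }\Delta=C\ell m^{3/4}r.
$$
\end{lemma}
\begin{proof}
Fix a critical point $c$. By~(\ref{trunc_eq}) and the inequality $n^\ell\ge m$,
\begin{equation}\label{split_eq}
\sum_{x\in I}g(x,c)\le\sum_{x\in I}g_\ell(x,c)+\sum_{x\in I}\big(D(x,c)-2\ell r\big)^++3r.
\end{equation}

Consider the first sum on the right. The set $I$ is a union of full blocks and at most $2\sqrt m+2$ further points. By Lemma~\ref{psd_l} and the Cauchy--Schwarz inequality, each further point contributes at most $3\ell r$, and a block $\beta$ contributes at most $\sqrt{3\ell r\,E(\beta,\ell)}$. By~(\ref{E_eq}), the blocks together contribute at most
$$
\sqrt{3\ell r\,(\sqrt m+1)\,A\ell mr}\le C\ell m^{3/4}r .
$$

For the second sum, list the points of $\mcO$ as $y_0=x_c,y_1,\dots,y_{m-1}$ so that $D(y_k,c)$ is non-increasing. Put $w_k=(D(y_k,c)-2\ell r)^+$. For $j<k$ we have $D(y_j,y_k)\ge D(y_k,c)$. This has two consequences:
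$$
\sum_{k\ge1}k\,w_k\le T(\mcO,\ell)\le A\ell mr,\qquad\text{and}\qquad w_k\le C\sqrt{\ell m}\,r\quad\text{for }k\ge1,
$$
the second by Lemma~\ref{sep_l}. Using the second bound for $k\le m^{1/4}$ and the first for $k>m^{1/4}$, we get $\sum_{k\ge1}w_k\le C\ell m^{3/4}r$. The remaining term $w_0\le D(x_c,c)$ occurs in~(\ref{split_eq}) only if $x_c\in I$.

Now sum~(\ref{der_eq}) over $I$. The terms involving $G$ telescope to a quantity that is at least $-2r$, and the lemma follows.
\end{proof}

Put $\varepsilon=4^{-n}\kappa$.

\begin{lemma}\label{cycle_l}
If $m$ is larger than a constant depending only on $n$, then there are disks $U_x\ni x$, for $x\in\mcO$, of depth at least $\varepsilon mr$, such that $f(U_x)\subset U_{f(x)}$ and one of the disks contains a critical point.
\end{lemma}
\begin{proof}
The multiplier of $\mcO$ is a nonzero constant, so its absolute value at $v$ is $1$. Thus $\sum_{x\in\mcO}\log f^\#(x)=0$, and there is a function $s\colon\mcO\to\mathbb R$ with
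$$
s(f(x))=s(x)-\log f^\#(x).
$$
It is unique up to an additive constant. Choose the smallest constant for which
\begin{equation}\label{s_eq}
s(x)\ge3r\quad\text{and}\quad s(x)\ge D(x,c)\qquad\text{for all $x\in\mcO$ and all critical points $c$}.
\end{equation}
Let $U_x$ be the disk of depth $s(x)$ around $x$. By Lemma~\ref{disk_l}, $f(U_x)\subset U_{f(x)}$.

Let $x_0$ be a point where $s$ takes its minimum $s_0$, and put $x_j=f^j(x_0)$. We apply Lemma~\ref{sum_l} to $I=\{x_0,\dots,x_{j-1}\}$ and use $D(x_c,c)\le s(x_c)$. This gives
\begin{equation}\label{rec_eq}
s(x_j)\le s_0+\Delta-jL+\sum_{c\,:\,x_c\in\{x_0,\dots,x_{j-1}\}}s(x_c),\qquad 0\le j\le m.
\end{equation}
Let $\theta_1,\dots,\theta_{2n-2}$ be the numbers $s(x_c)$, listed in the order in which the points $x_c$ occur among $x_0,\dots,x_{m-1}$. Since $L>0$, inequality~(\ref{rec_eq}) gives $\theta_k\le s_0+\Delta+\theta_1+\dots+\theta_{k-1}$. By induction,
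$$
s_0+\Delta+\theta_1+\dots+\theta_{2n-2}\le4^{n-1}(s_0+\Delta).
$$
Taking $j=m$ in~(\ref{rec_eq}), we obtain $mL\le\Delta+\sum_k\theta_k\le4^{n-1}(s_0+\Delta)$. As $L\ge\kappa r/2$, it follows that
$$
s_0\ge2\varepsilon mr-C\ell m^{3/4}r .
$$
Recall that $\ell=\lceil\log_nm\rceil$. So for large $m$ we have $s_0\ge\varepsilon mr>3r$.

By the minimality of the additive constant, one of the inequalities in~(\ref{s_eq}) is an equality. It cannot be $s(x)=3r$. Hence $s(x)=D(x,c)$ for some $x$ and $c$, and then $c\in U_x$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{capture_l}]
We take $v$ from Lemma~\ref{place_l} and the disks from Lemma~\ref{cycle_l}. Then (ii) and (iv) hold. Since $L>0$ and $L$ is invariant under conjugation,~(\ref{Lr_eq}) shows that every conjugate of $f$ has $r>0$. This is (i).

It remains to prove (iii). If $m_0$ is large, then $\varepsilon m_ir$ exceeds the bound in Lemma~\ref{sep_l}. So the $m_i$ disks around the points of $\mcO_i$ are pairwise disjoint. Suppose that one of them contains a point of $\mcO_j$ with $j\ne i$. By (ii), $m_i$ divides $m_j$, and each of the $m_i$ disks contains $m_j/m_i$ points of $\mcO_j$, as well as one point of $\mcO_i$. Each disk therefore contains at least $(m_j/m_i)^2$ ordered pairs of distinct points of $\mcO_i\cup\mcO_j$. For large $m_0$, each such pair contributes at least $\varepsilon m_ir/2$ to $T(\mcO_i\cup\mcO_j,\ell_i)$. By~(\ref{T_eq}),
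$$
\frac{\varepsilon}{2}\,m_j^2\,r\le T(\mcO_i\cup\mcO_j,\ell_i)\le A\,\frac{\ell_i}{m_i}\,m_j^2\,r .
$$
This is impossible when $m_i$ is large. All the conditions that we have imposed on $m_0$ depend only on $n$.
\end{proof}

\section{Thurston's iteration in a degenerating family}\label{thurston_sec}
In this section we prove Lemma~\ref{thurston_l}. We first recall the facts that we need from Douady and Hubbard~\cite{DH}.

Let $\Theta\colon S^2\to S^2$ be a \emph{Thurston map}, that is, an orientation-preserving branched covering of degree $n$ with finite postcritical set $P$. Assume that $|P|\ge4$. Let $\mcT$ be the Teichm\"uller space of $(S^2,P)$. Its points are classes $[\psi]$ of homeomorphisms $\psi\colon S^2\to\bbP^1$, and it is the universal cover of the space $\mcM_{0,P}$ of injections $P\to\bbP^1$ modulo M\"obius transformations. For $Y=[\psi]$ there is a homeomorphism $\psi'$ such that $f_Y=\psi\circ\Theta\circ(\psi')^{-1}$ is rational. The \emph{pullback map} is defined by $\sigma(Y)=[\psi']$. We normalize $\psi$ and $\psi'$ by sending three chosen points of $P$ to $0,1,\infty$. Then $f_Y\in\Rat_n$ depends only on $Y$.

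\medskip
(T1) The map $\sigma$ is holomorphic and does not increase the Teichm\"uller distance. The map $Y\mapsto f_Y$ is continuous. Neither map changes when $\Theta$ is deformed continuously through Thurston maps with postcritical set $P$.

(T2) Suppose that the orbifold of $\Theta$ is hyperbolic, which is the case if $\Theta$ has a periodic critical point of period at least $3$. If the sequence $\sigma^k(Y)$ projects to a relatively compact subset of $\mcM_{0,P}$, then it converges to the unique fixed point of $\sigma$; see~\cite[\S5]{DH}.

\begin{proof}[Proof of Lemma~\ref{thurston_l}]
Let $t$ be a local coordinate at $v$, and put $w_i=f^{m_i}(c_i)$. After conjugating by a constant M\"obius transformation, we may assume that the points of $P$ and the points $w_i$ are holomorphic functions of $t$ on a small disk $\Omega$ around $0$. For such points, $D_v(x,y)=\ord_0(x-y)$. We shrink $\Omega$ whenever necessary. In particular, for $t\in\Omega^*=\Omega\setminus\{0\}$, the map $f_t$ has degree $n$ and the points of $P$ take distinct values, which form a set $P(t)$.

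\medskip
\emph{Step 1: closing the critical orbits.} Let $e_i$ be the maximum of $D_v(c_i,y)$ over $y\in P\setminus\{c_i\}$, and put $\rho_i=|t|^{e_i+1/2}$. For small $t$, the round disks $|z-c_i(t)|\le\rho_i$ are pairwise disjoint, and each of them meets $P(t)$ only at its center. By~(\ref{close_eq}),
$$
|w_i(t)-c_i(t)|=O(|t|^{1/2}\rho_i).
$$
Fix a smooth function $\eta$ that is supported in the unit disk and equals $1$ for $|z|\le1/2$. Put
$$
\varphi_t(z)=z+\sum_{i=1}^q\big(c_i(t)-w_i(t)\big)\,\eta\Big(\frac{z-c_i(t)}{\rho_i}\Big).
$$
For small $t$, this is a diffeomorphism of the sphere with dilatation $1+O(|t|^{1/2})$. It sends $w_i(t)$ to $c_i(t)$, and it fixes all points of $P(t)$ other than the $c_i(t)$. Hence $\varphi_t\circ f_t$ is a Thurston map with postcritical set $P(t)$, for which $c_i(t)$ is a periodic critical point of period $m_i$.

Let $\bbH\to\Omega^*$, $\tau\mapsto t=t_0e^{2\pi i\tau}$, be the universal covering. Identify $P$ with a subset of $S^2$, and choose orientation-preserving homeomorphisms $\psi_\tau\colon S^2\to\bbP^1$ that depend continuously on $\tau$ and send each $y\in P$ to $y(t)$. Then $X(\tau)=[\psi_\tau]$ is a holomorphic map $\bbH\to\mcT$. The maps
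$$
\Theta_\tau=\psi_\tau^{-1}\circ\varphi_t\circ f_t\circ\psi_\tau
$$
form a continuous family of Thurston maps with postcritical set $P$. By (T1), they all have the same pullback map $\sigma$.

Put $X^+(\tau)=[\varphi_t^{-1}\circ\psi_\tau]$. The map $(\varphi_t^{-1}\circ\psi_\tau)\circ\Theta_\tau\circ\psi_\tau^{-1}=f_t$ is rational, so $\sigma(X^+(\tau))=X(\tau)$. The bound on the dilatation of $\varphi_t$ gives
\begin{equation}\label{plus_eq}
\dist(X^+(\tau),X(\tau))=O(|t|^{1/2}).
\end{equation}
Since $\sigma$ does not increase distances, we conclude that for every $k\ge0$,
\begin{equation}\label{disp_eq}
\dist\big(\sigma^k(X(\tau)),X(\tau)\big)=O(k|t|^{1/2}).
\end{equation}

\medskip
\emph{Step 2: the iterates descend to the punctured disk.} The homeomorphism $\omega=\psi_\tau^{-1}\circ\psi_{\tau+1}$ fixes $P$ pointwise, and its isotopy class relative to $P$ does not depend on $\tau$. It acts on $\mcT$ by $[\psi]\mapsto[\psi\circ\omega]$, and this action sends $X(\tau)$ to $X(\tau+1)$. The maps $\Theta_\tau$ and $\Theta_{\tau+1}=\omega^{-1}\circ\Theta_\tau\circ\omega$ have the same pullback map, so $\sigma$ commutes with the action of $\omega$. Therefore each $\sigma^k\circ X$ descends to a holomorphic map $\Omega^*\to\mcM_{0,P}$. The domain $\Omega^*$ is the same for all $k$, and we no longer shrink it.

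\medskip
\emph{Step 3: cross-ratios.} Fix four points of $P$. Their cross-ratio along $\sigma^k\circ X$ is a holomorphic function $\chi_k\colon\Omega^*\to\bbC\setminus\{0,1\}$. The function $\chi_0$ is meromorphic at $0$. After reordering the four points, we may assume that
$$
\chi_0(t)=bt^a(1+O(t)),\qquad b\ne0,
$$
where either $a\ge1$, or $a=0$ and $b\ne1$. Our aim is to show that $a=0$.

The cross-ratio does not increase distances from $\mcT$ to $\bbC\setminus\{0,1\}$ with its suitably normalized hyperbolic metric. Near $0$, that metric is comparable to $|dz|/(|z|\log|z|^{-1})$. So~(\ref{disp_eq}) implies that, for each fixed $k$,
$$
\frac{\chi_k(t)}{\chi_0(t)}=1+O\big(|t|^{1/2}\log|t|^{-1}\big)\qquad\text{as }t\to0 .
$$
Thus every $\chi_k$ extends holomorphically to $\Omega$, with the same leading term $bt^a$.

By Montel's theorem, the sequence $\chi_k$ is normal on $\Omega^*$. Let $\chi$ be the limit of a subsequence. The functions $t^a/\chi_k$ are holomorphic on $\Omega$ and equal $1/b$ at $0$. By the maximum principle, they cannot tend to zero on a circle around $0$, so $\chi\not\equiv\infty$. Hence $\chi$ is holomorphic on $\Omega^*$, the convergence extends to $\Omega$, and $\chi$ has leading term $bt^a$. In particular, $\chi$ is not identically $0$ or $1$. By Hurwitz's theorem, it omits $0$ and $1$ on $\Omega^*$.

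It follows that for each $t\in\Omega^*$ the sequence $\chi_k(t)$ stays in a compact subset of $\bbC\setminus\{0,1\}$. This holds for every choice of four points, so $\sigma^k(X(\tau))$ projects to a relatively compact subset of $\mcM_{0,P}$. By (T2), this sequence converges to the fixed point of $\sigma$, which does not depend on $\tau$. Hence $\chi$ is constant, and $a=0$.

\medskip
\emph{Step 4: good reduction.} We have shown that all cross-ratios of $P(t)$ have limits in $\bbC\setminus\{0,1\}$ as $t\to0$. So $P(t)$ converges in $\mcM_{0,P}$, and $X(\tau)$ converges to a point $Y\in\mcT$ as $\tau\to\infty$ along the imaginary axis. By~(\ref{plus_eq}), $X^+(\tau)$ converges to $Y$ as well.

For the normalization we choose the three points $f(c_1)$, $f^2(c_1)$, $f^3(c_1)$ of $P$. They are fixed by $\varphi_t$, because $m_1\ge4$. Let $\gamma$ be the M\"obius transformation over $K$ that sends them to $0,1,\infty$. Then
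$$
\gamma_t\circ f_t\circ\gamma_t^{-1}=f_{X^+(\tau)},
$$
and by (T1) this converges to $f_Y\in\Rat_n$. The left-hand side is meromorphic in $t$, so it has the same limit as $t\to0$ in any way. Thus $\gamma\circ f\circ\gamma^{-1}$ has good reduction at $v$.
\end{proof}

\end{document}
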